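\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}

\title{Lines on zero loci of homogeneous vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

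\begin{document}
\begin{abstract}
Let $Z$ be any smooth zero locus, of the expected dimension, of a
completely reducible globally generated homogeneous bundle on a
rational homogeneous space. We prove that a family of lines of
anticanonical degree $\iota$ on $Z$ has dimension at most
$\max\{\dim Z+\iota-3,\,\dim Z-2\}$. Hence lines have the expected
dimension on every Fano manifold of this kind. We deduce that the
$k$-planes on a hypersurface of degree $d$ in $\PP^n$ have the
expected dimension for $n\ge\binom{d+k-1}{k}$, provided that the
obstructed $(k-1)$-planes, if there are any, have codimension at
least $2n$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We work over $\CC$, and varieties are reduced and irreducible.
Let $M=G/P$ be a rational homogeneous space, of any Picard number,
embedded by an ample line bundle $L$. We call a vector bundle on $M$
\emph{admissible} if it is homogeneous, completely reducible, and
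globally generated. Let $Z$ be the zero scheme of a section $s$ of
an admissible bundle $E$, and let $F_1(Z)$ be its Hilbert scheme of
lines. For an irreducible family of lines with member $\ell$, put
\[
 z=\dim M-\rank E,\qquad \iota_M=c_1(M)\cdot\ell,\qquad
 \iota=\iota_M-c_1(E)\cdot\ell.
\]
If $Z$ is smooth of dimension $z$, then $\iota=-K_Z\cdot\ell$, and
$F_1(Z)$ has dimension at least $z+\iota-3$ at $[\ell]$.
Such zero loci are a principal source of Fano manifolds. They include
the models of Mukai \cite{Mukai}, the fourfolds of K\"uchle
\cite{Kuchle}, and the smooth Fano schemes of linear spaces on
complete intersections.

\begin{ques}\label{ques:lines}
Suppose that $Z$ is a smooth Fano variety of dimension $z$, with no
generality assumption on $s$. Does every component of $F_1(Z)$ have
dimension $z+\iota-3$?
\end{ques}

For a line bundle on $\PP^n$ this is the de Jong--Debarre conjecture,
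and for a sum of line bundles on $\PP^n$ it is a conjecture of
Canning \cite{Canning}. Bundles that do not split connect it with a
second problem. Let $X\subset\PP^n$ be defined by forms of degrees
$d_1,\ldots,d_a\ge2$, let $F_k(X)$ be its Fano scheme of $k$-planes,
and put
\[
 \delta_k=(k+1)(n-k)-\sum_i\binom{d_i+k}{k},\qquad
 D_k=\sum_i\binom{d_i+k-1}{k}.
\]
The following is the main case of \cite[Question~1.1]{BR}.

\begin{ques}[Beheshti--Riedl]\label{ques:planes}
For which $(n,d,k)$ does $F_k(X)$ have the expected dimension
$\delta_k$ for every smooth hypersurface $X\subset\PP^n$ of degree $d$?
\end{ques}

Yu answers Question~\ref{ques:lines} for hypersurfaces in $\PP^n$
\cite{Yu}, and Canning for complete intersections whose degrees sum
to at most seven \cite{Canning}. Explicit descriptions of the lines
are known for Fano threefolds of Picard number one (see \cite{KPS})
and for Gushel--Mukai varieties \cite{DK}.
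For Question~\ref{ques:planes}, Harris--Mazur--Pandharipande obtain
the expected dimension when $n$ is very large \cite{HMP}. Starr finds
one component of the expected dimension for $n\ge D_k+k$
\cite{Starr}. Beheshti--Riedl prove that all components have the
expected dimension for $n\ge2D_k+k-2$, and that $F_k(X)$ is
irreducible for $n\ge2D_k+k$ \cite{BR}. Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $Z$ is smooth of dimension $z$, and let $S$ be an
irreducible component of $F_1(Z)$.
\begin{enumerate}[(i)]
\item If $\iota\ge1$, then $\dim S=z+\iota-3$, and $F_1(Z)$ is a
local complete intersection along $S$.
\item If $\iota\le0$, then $\dim S\le z-2$.
\end{enumerate}
\end{thm}

This answers Question~\ref{ques:lines} affirmatively. The statement
is false without complete reducibility (\S\ref{subsec:examples}).
It follows from a result for an arbitrary section. Let
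$\Sigma\subset Z$ be the closed set where $ds\colon T_M|_Z\to E|_Z$
is not surjective. Its complement $Z^\circ$ is the locus where $Z$ is
smooth of dimension $z$.

\begin{thm}\label{thm:singular}
Let $S\subset F_1(Z)$ be a closed subvariety of dimension $m$, and
let $Y$ be the union of its lines. If
\[
 m>\max\{z+\iota-3,\,z-2\},
\]
then every point of $Y$ lies on a line of $S$ that meets $\Sigma$.
In particular $\Sigma$ is nonempty, and $\dim\Sigma\ge m-2\iota_M+4$.
\end{thm}

The lines on $F_{k-1}(X)$ are the pencils of hyperplanes in the
$k$-planes of $X$, so Theorem~\ref{thm:singular} applies to
Question~\ref{ques:planes}. Call a $(k-1)$-plane in $X$
\emph{obstructed} if $F_{k-1}(X)$ is not smooth of dimension
$\delta_{k-1}$ at the corresponding point.

\begin{cor}\label{cor:planes}
Let $2\le k\le n-1$. Suppose that the locus of obstructed
$(k-1)$-planes in $X$ is empty or has dimension at most
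$\delta_{k-1}-2n$.
\begin{enumerate}[(i)]
\item Every component of $F_k(X)$ has dimension at most
$\max\{\delta_k,\,\delta_{k-1}-2k\}$. If $n\ge D_k$, every component
has dimension $\delta_k$.
\item If $n\ge D_k+k+1$, then $F_k(X)$ is nonempty and irreducible.
\end{enumerate}
\end{cor}

For $d\ge3$ and $k\ge2$, the Fermat hypersurface has too many
$k$-planes when $n=D_k-1$. Thus $D_k$ is the smallest threshold that
could hold for all smooth hypersurfaces. We do not remove the
hypothesis on obstructed planes, and Question~\ref{ques:planes}
remains open for hypersurfaces that violate it.

As in \cite{LT,Yu}, we study the cone swept by the lines of $S$
through a general point of $Y$. Put $c=z-\dim Y$. If $S$ is too
large and this cone avoids $\Sigma$, then the cone has dimension
greater than $c$, and the conormal determinant of $Y$ gives a section
of $\Omega_Z^c\otimes L^{-l}$ on it with $l>c$. The new ingredient is
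a vanishing theorem that excludes such a section on every projective
variety of dimension greater than $c$ mapping generically finitely
into $Z^\circ$. We derive it from linear resolutions of admissible
bundles. Sections with $l=c$ do occur, so the exact twist is needed.

We prove the vanishing theorem in \S\ref{sec:vanishing} and compute
the conormal determinant in \S\ref{sec:cone}. The results stated
above are proved in \S\ref{sec:proof}, which also contains the
sharpness examples. In \S\ref{sec:comparison}, we compare them with
earlier work and describe the case that is left open.

\section{Linear Resolutions and a Vanishing Theorem}\label{sec:vanishing}
We resolve an admissible bundle by successive negative powers of $L$
and deduce the vanishing of twisted forms on varieties mapping to
$Z^\circ$.

Take $G$ semisimple and simply connected, fix a Borel subgroup
$B\subset P$, and let $\pi\colon G/B\to M$ be the projection. By the
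Borel--Weil theorem, an admissible bundle is a direct sum of bundles
$\pi_*H$, where $H$ is a globally generated line bundle on $G/B$.
A homogeneous bundle is completely reducible exactly when the
unipotent radical of $P$ acts trivially on its fiber. Hence symmetric
powers of admissible bundles are admissible.

\subsection{Partial Diagonals}
For $r\ge0$, put $M_r=G/B\times M^r$. Write its points as
$(b,x_1,\ldots,x_r)$, set $x_0=\pi(b)$, and let
$q_r\colon M_r\to M$ send such a point to $x_r$. For $1\le i\le r$,
let $\Delta_i\subset M_r$ be the locus $x_{i-1}=x_i$. These smooth
subvarieties meet transversally, so the ideal $\calI_r$ of their
union is the product of their ideals. Given a globally generated
line bundle $H$ on $G/B$, define
\[
 \calF_r=\calI_r\otimes(H\boxtimes L\boxtimes\cdots\boxtimes L),
 \qquad \calF_0=H.
\]

\begin{lem}\label{lem:diagonals}
One has $R^jq_{r*}\calF_r=0$ for all $j>0$ and $r\ge0$.
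\end{lem}
\begin{proof}
We use the following theorem of Inamdar--Mehta and Bezrukavnikov
\cite{IM}, \cite[Proposition~1.6]{Bez}. In positive characteristic,
$(G/B)^{r+1}$ has a Frobenius splitting that is compatible with each
diagonal $b_{i-1}=b_i$ and with the preimage of each Schubert variety
under the first projection.

Let $\partial\subset G/B$ be the reduced sum of the Schubert divisors,
which is ample. The morphism $(G/B)^{r+1}\to M_r$ pushes the structure
sheaf forward to the structure sheaf. The splitting therefore
descends to a splitting of $M_r$ compatible with the reduced union
\[
 \Gamma=(\partial\times M^r)\cup\Delta_1\cup\cdots\cup\Delta_r
\]
\cite[Lemma~3.1]{Bez}. On a projective variety, the ideal of a
compatibly split subscheme has no higher cohomology after twisting by
an ample line bundle \cite[Proposition~3]{MR}. By semicontinuity,
as in \cite[Corollary~1.7]{Bez}, we obtain
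$H^j(M_r,\calI_\Gamma\otimes A)=0$ over $\CC$ for $j>0$ and $A$ ample.

The reduced Cartier divisor $\partial\times M^r$ contains no
$\Delta_i$, so $\calI_\Gamma=\calI_r(-\partial\times M^r)$.
For $p\ge0$, take the ample line bundle
\[
 A=\bigl(H(\partial)\boxtimes L\boxtimes\cdots\boxtimes L\bigr)
 \otimes q_r^*L^p.
\]
This gives $H^j(M_r,\calF_r\otimes q_r^*L^p)=0$. For large $p$,
Serre vanishing and the Leray spectral sequence identify this group
with $H^0(M,R^jq_{r*}\calF_r\otimes L^p)$. The lemma follows.
\end{proof}

The next statement is a sheaf-theoretic form of the Koszul property
of section rings of flag varieties.

\begin{prop}\label{prop:resolution}
Let $E'$ be an admissible bundle. There are vector bundles
$K_0=E',K_1,K_2,\ldots$ on $M$, finite-dimensional vector spaces
$V_r$, and exact sequences
\begin{equation}\label{eq:resolution}
 0\longrightarrow K_{r+1}\otimes L^{-1}\longrightarrow
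 V_r\otimes\calO_M\longrightarrow K_r\longrightarrow0
 \qquad(r\ge0).
\end{equation}
\end{prop}
\begin{proof}
We may assume that $E'=\pi_*H$. Put $K_r=q_{r*}\calF_r$ and
$V_r=H^0(M_r,\calF_r)$. In $M_{r+1}=M_r\times M$, the subvariety
$\Delta_{r+1}$ is the graph of $q_r$. Since
$\calI_{r+1}=\calI_r\cdot\calI_{\Delta_{r+1}}$, restriction to this
graph gives
\[
 0\longrightarrow\calF_{r+1}\longrightarrow\calF_r\boxtimes L
 \longrightarrow\calF_r\otimes q_r^*L\longrightarrow0,
\]
where the last sheaf is placed on $\Delta_{r+1}\simeq M_r$.
Apply $q_{r+1*}$ and use Lemma~\ref{lem:diagonals} to get
\[
 0\longrightarrow K_{r+1}\longrightarrow V_r\otimes L
 \longrightarrow K_r\otimes L\longrightarrow0.
\]
This is \eqref{eq:resolution} twisted by $L$. As $K_0=E'$ is locally
free, so is every $K_r$ by induction.
\end{proof}

\subsection{Vanishing after Pullback}
In the rest of this section, $W$ is a smooth projective variety and
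$f\colon W\to M$ is generically finite onto its image. Then $f^*L$
is nef and big, and the Kawamata--Viehweg theorem
\cite[Theorem~4.3.1]{Lazarsfeld} gives
\begin{equation}\label{eq:KV}
 H^j(W,f^*L^{-p})=0\qquad(p\ge1,\ j<\dim W).
\end{equation}

\begin{prop}\label{prop:vanishing}
If $E'$ is admissible and $0\le j<\min\{l,\dim W\}$, then
\[
 H^j\bigl(W,f^*(E'^\vee\otimes L^{-l})\bigr)=0.
\]
\end{prop}
\begin{proof}
Put $C_r=f^*(K_r^\vee\otimes L^{r-l})$. The sequences
\eqref{eq:resolution} consist of vector bundles, so they remain exact
after dualizing and pulling back. This gives
\[
 0\longrightarrow C_r\longrightarrow V_r^\vee\otimes f^*L^{r-l}
 \longrightarrow C_{r+1}\longrightarrow0.
\]
For $0\le r\le j$ we have $r<l$ and $j-r<\dim W$. By \eqref{eq:KV},
the middle term has no cohomology in degree $j-r$. Hence
$H^{j-r-1}(C_{r+1})$ surjects onto $H^{j-r}(C_r)$. Composing these
surjections shows that $H^j(C_0)$ is a quotient of
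$H^{-1}(C_{j+1})=0$.
\end{proof}

\subsection{Twisted Forms}
\begin{lem}\label{lem:forms}
Suppose that $f(W)\subset Z^\circ$. Let $c\ge0$ and $l$ be integers with
\[
 H^j\bigl(W,f^*(\Sym^jE^\vee\otimes L^{-l})\bigr)=0
 \qquad(0\le j\le c).
\]
Then $H^0(W,f^*(\Omega^c_{Z^\circ}\otimes L^{-l}))=0$.
\end{lem}
\begin{proof}
Let $\frg$ be the Lie algebra of $G$. On $Z^\circ$, both maps in
\[
 \frg\otimes\calO\longrightarrow T_M|_{Z^\circ}
 \xrightarrow{\ ds\ }E|_{Z^\circ}
\]
are surjective. The kernel $\calT$ of their composite is therefore a
vector bundle surjecting onto $T_{Z^\circ}=\ker ds$. Thus
$\Omega^c_{Z^\circ}$ is a subbundle of $\bigwedge^c\calT^\vee$.
The sequence $0\to E^\vee\to\frg^\vee\otimes\calO\to\calT^\vee\to0$
gives the exact Koszul complex
\[
 0\to\Sym^cE^\vee\to\Sym^{c-1}E^\vee\otimes\frg^\vee\to\cdots\to
 \textstyle\bigwedge^c\frg^\vee\otimes\calO\to\bigwedge^c\calT^\vee\to0
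\]
of vector bundles on $Z^\circ$. Its term in homological degree $j$ is
$\Sym^jE^\vee\otimes\bigwedge^{c-j}\frg^\vee$. After twisting by
$L^{-l}$ and pulling back, this term has no $H^j$ by hypothesis.
Hence $f^*(\bigwedge^c\calT^\vee\otimes L^{-l})$ has no nonzero
section, and neither does its subbundle.
\end{proof}

Applying Proposition~\ref{prop:vanishing} to the admissible bundles
$\Sym^jE$, we obtain the vanishing theorem.

\begin{thm}\label{thm:forms}
If $f(W)\subset Z^\circ$ and $0\le c<\min\{l,\dim W\}$, then
\[
 H^0\bigl(W,f^*(\Omega^c_{Z^\circ}\otimes L^{-l})\bigr)=0.
\]
\end{thm}

\section{The Conormal Determinant on a Cone of Lines}\label{sec:cone}
We attach a twisted form to a family of lines through a fixed point.
The two steps are to identify a determinant from its restriction to
the contracted section, and to bound its degree by deformation
theory. Both appear for hypersurfaces in \cite[\S\S2 and 4]{Yu}.
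We carry them out on a resolution, where a saturated subsheaf can
replace the Nash modification.

Let $S\subset F_1(Z)$ be a closed subvariety of dimension $m$, with
universal line $\calW\to S$ and evaluation $e\colon\calW\to Z$. Put
\[
 Y=e(\calW),\qquad y=\dim Y,\qquad c=z-y.
\]
Let $Y_\Sigma\subset Y$ be the union of the lines of $S$ that meet
$\Sigma$. It is closed because $S$ is projective, and it contains
$Y\cap\Sigma$. Throughout this section we assume that
$Y_\Sigma\ne Y$. Then $Y^\circ=Y_{\sm}\setminus Y_\Sigma$ is a
nonempty smooth locally closed subvariety of $Z^\circ$ of codimension
$c\ge0$.

By generic smoothness there is a nonempty open
$\calW^\circ\subset\calW$, lying over $S_{\sm}$, on which $e$ is a
smooth morphism to $Y^\circ$ of relative dimension $m+1-y$.
Choose $x\in e(\calW^\circ)$ and a closed subvariety
$T_0\subset e^{-1}(x)$ meeting $\calW^\circ$. Let $T\to T_0$ be a
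projective resolution, and put $U=T\times_S\calW$. This is a
$\PP^1$-bundle over $T$ with an evaluation map $f\colon U\to Y$.
It has a section $\sigma$ that $f$ contracts to $x$.

\begin{prop}\label{prop:cone}
The morphism $f$ is generically finite onto its image, and
$f(U)\subset Z^\circ$. There is an integer
\begin{equation}\label{eq:twist}
 l\ge c+m-(z+\iota-3)
\end{equation}
such that $H^0(U,f^*(\Omega^c_{Z^\circ}\otimes L^{-l}))\ne0$.
\end{prop}
\begin{proof}
Distinct lines through $x$ have no other common point, so $f$ is
generically finite. Since $x\notin Y_\Sigma$, no line of $S$ through
$x$ meets $\Sigma$. Hence $f(U)\subset Z^\circ$.

On $Y^\circ$, the determinant of the conormal bundle is a line
subbundle of $\Omega^c_{Z^\circ}|_{Y^\circ}$. Pull it back to
$f^{-1}(Y^\circ)$, and let $A\subset f^*\Omega^c_{Z^\circ}$ be its
saturated extension to $U$. The sheaf $A$ is reflexive of rank one on
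a smooth variety, hence invertible. It is a subbundle outside a
closed set of codimension at least two. That set does not dominate
$T$, so $A$ is a subbundle along the whole of a general fiber.

The section $\sigma$ lies in $f^{-1}(Y^\circ)$ and is contracted by
$f$. Thus $A$ and $f^*L$ are both trivial on $\sigma$. Since $f^*L$
has degree one on fibers, we have $\Pic U=\Pic T\oplus\ZZ[f^*L]$, and
restriction to $\sigma$ gives
\[
 A\simeq f^*L^l,
\]
where $l$ is the degree of $A$ on a fiber. The inclusion of $A$ is
the required section.

It remains to bound $l$. Let $\ell$ be a general fiber. It is a line
in $Z^\circ$, the point $[\ell]$ is smooth on $S$, and the
corresponding fiber of $\calW$ meets $\calW^\circ$. The tangent space
$T_{[\ell]}S$ is an $m$-dimensional subspace of $H^0(N_{\ell/Z})$.
Let $N'\subset N_{\ell/Z}$ be the saturation of the subsheaf that it
generates. At a point $u$ of $\ell$ lying in $\calW^\circ$,
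surjectivity of $de$ onto $T_uY$ shows that these sections span
$T_uY/T_u\ell$. Hence $N'$ has rank $y-1$. It is generically generated
by global sections, so its splitting on $\ell\simeq\PP^1$ has no
negative summand. Therefore
\begin{equation}\label{eq:degree}
 m\le h^0(N')=\deg N'+y-1.
\end{equation}

The bundle $N_{\ell/Z}/N'$ is a rank-$c$ quotient of $T_Z|_\ell$ that
agrees generically with the normal bundle of $Y^\circ$.
Thus $\det(N_{\ell/Z}/N')^\vee$ and $A|_\ell$ are line subbundles of
$\Omega^c_{Z^\circ}|_\ell$ that agree generically, and so they are
equal. Since $\deg N_{\ell/Z}=\iota-2$, inequality \eqref{eq:degree}
gives
\[
 l=\deg N'-(\iota-2)\ge m-y-\iota+3=c+m-(z+\iota-3).\qedhere
\]
\end{proof}

\section{Dimension Bounds, Linear Spaces, and Irreducibility}\label{sec:proof}
We compare the form of Proposition~\ref{prop:cone} with the vanishing
theorem, and then specialize to Fano schemes of linear spaces.

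\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Suppose that $Y_\Sigma\ne Y$. In \S\ref{sec:cone}, take $T_0$ to be an
irreducible component of $e^{-1}(x)$ meeting $\calW^\circ$. Then
$\dim T_0=m+1-y$, and $m\ge z-1$ gives
\[
 \dim U=m+2-y\ge c+1.
\]
Since $m>z+\iota-3$, inequality \eqref{eq:twist} gives $l\ge c+1$.
The section in Proposition~\ref{prop:cone} now contradicts
Theorem~\ref{thm:forms}. Hence $Y_\Sigma=Y$.

For the last assertion, note that $N_{\ell/M}$ is globally generated
of degree $\iota_M-2$, so $h^0(N_{\ell/M}(-1))=\iota_M-2$. Thus the
lines of $S$ through any given point form a family of dimension at
most $\iota_M-2$. It follows that $m+1\le y+\iota_M-2$ and, if
$\Sigma$ is nonempty, that $\dim Y_\Sigma\le\dim\Sigma+\iota_M-1$.
For every closed subvariety $S\subset F_1(Z)$ we conclude that
\begin{equation}\label{eq:cover}
 Y_\Sigma=Y\quad\Longrightarrow\quad
 \Sigma\ne\varnothing\ \text{ and }\ \dim\Sigma\ge m-2\iota_M+4.
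\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $\Sigma$ is empty, so Theorem~\ref{thm:singular} gives
\[
 \dim S\le\max\{z+\iota-3,\,z-2\}.
\]
This proves (ii), and for $\iota\ge1$ it gives $\dim S\le z+\iota-3$.
The completed local ring of $F_1(Z)$ at $[\ell]$ is the quotient of a
power series ring in $h^0(N_{\ell/Z})$ variables by at most
$h^1(N_{\ell/Z})$ equations \cite[\S I.2]{Kollar}, and
$\chi(N_{\ell/Z})=z+\iota-3$. The upper bound applies to every
component through $[\ell]$. Hence all these components have dimension
$z+\iota-3$, and the equations form a regular sequence.
\end{proof}

\subsection{Linear Spaces and Irreducibility}
Let $V=\CC^{n+1}$, let $M=\Gr(k,V)$ with its Pl\"ucker line bundle
$L$, and let $\calS$ be the tautological subbundle. The scheme
$Z=F_{k-1}(X)$ is the zero scheme of a section of the admissible
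bundle $E=\bigoplus_i\Sym^{d_i}\calS^\vee$. Here $z=\delta_{k-1}$,
and $\Sigma$ is the locus of obstructed $(k-1)$-planes.

A line in $M$ is the pencil of subspaces lying between two subspaces
$\Pi\subset\Lambda$ of dimensions $k-1$ and $k+1$. The members of
this pencil cover $\Lambda$, so the pencil lies in $Z$ exactly when
$\PP(\Lambda)\subset X$. With reduced structures, $F_1(Z)$ is
therefore a $\Gr(k-1,k+1)$-bundle over $F_k(X)$, of relative dimension
$2k-2$. Since
\[
 c_1(\Sym^d\calS^\vee)=\frac dk\binom{d+k-1}{k-1}c_1(L)
 =\binom{d+k-1}{k}c_1(L),
\]
we have $\iota_M=n+1$ and $\iota=n+1-D_k$. Pascal's identity gives
\begin{equation}\label{eq:numbers}
 \delta_k=\delta_{k-1}-2k+(n-D_k),\qquad
 z+\iota-3=\delta_k+2k-2.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:planes}]
Let $R$ be a component of $F_k(X)$, and let $S$ be the component of
$F_1(Z)$ over it, so that $m=\dim R+2k-2$. If $m\ge z-1$ and
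$Y_\Sigma=Y$, then \eqref{eq:cover} shows that $\Sigma$ is nonempty of
dimension at least $z-2n+1$. This is excluded by hypothesis. Hence
\begin{equation}\label{eq:avoid}
 m\ge z-1\quad\Longrightarrow\quad Y_\Sigma\ne Y.
\end{equation}
Theorem~\ref{thm:singular} now gives $m\le\max\{z+\iota-3,z-2\}$.
By \eqref{eq:numbers}, this is the bound in (i), and the maximum in
(i) equals $\delta_k$ when $n\ge D_k$. The opposite inequality
$\dim R\ge\delta_k$ follows by counting local equations in
$\Gr(k+1,V)$. This proves (i).

Assume that $n\ge D_k+k+1$. Every component of $Z$ has dimension at
least $z$, so it meets $Z^\circ$. Thus $Z$ is a local complete
intersection of dimension $z$ that is regular in codimension one,
and hence is normal. For $j\le k$, the $j$-planes of $X$ containing a
given $(j-1)$-plane of $X$ are cut out by $D_j$ equations in
$\PP^{n-j}$. Since $D_j\le D_k\le n-k-1$, they form a nonempty
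connected set. By induction on $j$, the variety of flags
$\PP^0\subset\cdots\subset\PP^j\subset X$ is nonempty and connected,
and so is $F_j(X)$. In particular $F_k(X)$ is nonempty and $Z$ is
irreducible.

We claim that the lines of $S$ cover $Z$. We have
$m=z+\iota-3\ge z-1$, so \eqref{eq:avoid} allows us to use
\S\ref{sec:cone}. Choose a point of $\calW^\circ$. It consists of a
pencil $\Pi\subset\Lambda$ and a member $x=[\Lambda']$ of that pencil.
The pairs formed by a member of $R$ and a hyperplane in it make up a
variety of dimension $\delta_k+k$ mapping onto $Y$. Hence $\Lambda$
lies in a closed subvariety $R_x\subset R$, all of whose members
contain $\Lambda'$, with
\[
 \dim R_x\ge\delta_k+k-y=n-D_k-k+c\ge c.
\]
Keep $\Pi$ fixed, and let $T_0$ consist of the pencils
$\Pi\subset\Lambda_1$ with $\Lambda_1\in R_x$, marked at $x$.
Then $\dim U\ge c+1$, and Proposition~\ref{prop:cone} gives a nonzero
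section of $f^*(\Omega^c_{Z^\circ}\otimes L^{-l})$ with $l\ge c$.

Every subspace parametrized by $U$ contains $\Pi$. A complement of
$\Pi$ in $V$ therefore gives
$f^*\calS\simeq(\Pi\otimes\calO_U)\oplus f^*L^{-1}$. It follows that
each $f^*\Sym^jE^\vee$ is a direct sum of nonpositive powers of $f^*L$.
If $c\ge1$, then $l\ge1$, and \eqref{eq:KV} verifies the hypothesis
of Lemma~\ref{lem:forms}. This contradicts the existence of the
section. Hence $c=0$ and $Y=Z$, as claimed.

Finally, let $x=[\Lambda']$ be a general point of $Z$. By
\eqref{eq:avoid}, applied to each component of $F_1(Z)$, all lines
through $x$ lie in $Z^\circ$. They are free, since the general member
of any covering family in a smooth variety is free
\cite[Corollary~II.3.10.1]{Kollar}. Thus $F_1(Z)$ is smooth at every
line through $x$. These lines are parametrized by the product of the
projective space of hyperplanes in $\Lambda'$ and the set of
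$k$-planes of $X$ containing $\PP(\Lambda')$. This product is
connected, and the components of $F_1(Z)$ cut it in pairwise disjoint
nonempty closed subsets. So $F_1(Z)$ has only one component, and the
same holds for $F_k(X)$.
\end{proof}

\subsection{Sharpness Examples}\label{subsec:examples}
Let $X\subset\PP^n$ be the Fermat hypersurface of degree $d\ge3$.
It has a hyperplane section that is a cone over the Fermat
hypersurface $X'\subset\PP^{n-2}$. Joining the vertex to the
$(k-1)$-planes of $X'$ embeds $F_{k-1}(X')$ in $F_k(X)$. The expected
dimension of $F_{k-1}(X')$ is $\delta_{k-1}-2k$. For $k=1$, this is
the classical family of dimension $z-2$, which shows that
Theorem~\ref{thm:main}(ii) is sharp.

Now let $k\ge2$ and $n=D_k-1$. Since $D_k\ge\binom{k+2}{2}$, we have
\[
 \delta_{k-1}-2k=k\Bigl(\frac{d-1}{d}D_k-k-2\Bigr)\ge0,
 \qquad n-2\ge2k-1.
\]
These two inequalities imply that $F_{k-1}(X')$ is nonempty
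\cite[Th\'eor\`eme~2.1]{DM}. By \eqref{eq:numbers},
$\dim F_k(X)\ge\delta_k+1$. For $(d,k)=(3,2)$ this example satisfies
the hypothesis of Corollary~\ref{cor:planes}, because no line on a
smooth cubic is obstructed \cite{AK}. For other $(d,k)$, we do not
claim that $D_k$ is optimal among the hypersurfaces satisfying that
hypothesis.

A smooth quadric in $\PP^{2k+1}$ has $n=D_k+k$. It has no obstructed
$(k-1)$-planes and two families of $k$-planes. Hence the range in
Corollary~\ref{cor:planes}(ii) cannot be enlarged uniformly in the
degrees, for any $k$.

Complete reducibility is necessary in Theorem~\ref{thm:main}.
Let $V$ have dimension $z\ge3$, and put
\[
 M=\PP(V)\times\PP(\Sym^2V\oplus\CC),\qquad
 E=\bigl((\Sym^2V\otimes\calO)/\calO(-2)\bigr)\boxtimes\calO(1),
\]
with $L=\calO(1,1)$. The bundle $E$ is homogeneous and globally
generated. The section sending $([v],[q:t])$ to $q\bmod v^2$ vanishes
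on the $\PP^1$-bundle $Z=\PP(\calO(-2)\oplus\calO)$ over $\PP(V)$.
This is smooth of the expected dimension $z$, and it is Fano since
$-K_Z=\calO(z-2,2)|_Z$. The lines in $\PP(V)\times\{[0:1]\}$ have
$\iota=z-2\ge1$. They form a family of dimension $2z-4$, whereas
$z+\iota-3=2z-5$.

\section{Comparison with Earlier Approaches}\label{sec:comparison}
We explain how bundles of higher rank differ from the hypersurface
case, and what our results leave of Question~\ref{ques:planes}.

\subsection{The Swept Variety}
For a smooth hypersurface in $\PP^n$, the inequality of \cite{Yu}
reads
\begin{equation}\label{eq:Yu}
 m\le\max\{z+\iota-3-2c,\,z-2\}
\end{equation}
in our notation. It is proved with Chern classes on the Nash
modification of $Y$. It implies that every component of $F_1(Z)$
covers $Z$ when $\iota\ge2$.

Both statements fail for general admissible bundles. Take $d\ge3$,
$k\ge2$, $n=D_k+1$, and a general hypersurface $X\subset\PP^n$ of
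degree $d$. By \cite[Th\'eor\`eme~2.1]{DM}, $Z=F_{k-1}(X)$ is smooth
of dimension $z$ and $F_k(X)$ is nonempty. Here $\iota=2$, so a
component of $F_1(Z)$ has dimension $m=z-1$. Its lines sweep a
variety of dimension at most $\delta_k+k=z-k+1$. Thus $c\ge k-1\ge1$,
which violates \eqref{eq:Yu}.

In this example the cone $U$ used in the proof of
Theorem~\ref{thm:singular} has dimension $c+1$.
Proposition~\ref{prop:cone} gives $l\ge c$, and
Theorem~\ref{thm:forms} forces $l=c$. Hence the condition $l>c$ in
Theorem~\ref{thm:forms} is optimal for arbitrarily large values of $c$.

\subsection{Vanishing Theorems}
When $W=Z$ is a complete intersection in projective space, the
vanishing of twisted forms is classical; see \cite{Flenner}.
For Schur powers of a positive bundle, Demailly proves vanishing
after twisting by a power of the determinant that depends on the
length of the partition \cite{Demailly}.
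Proposition~\ref{prop:vanishing} is of the same kind, but its twist
depends only on the cohomological degree, and it holds on every
$G/P$. The splitting of partial diagonals behind it was used in
\cite{IM,Bez} to prove that coordinate rings of Schubert varieties
are Koszul. Landsberg--Tommasi \cite{LT} propose, for hypersurfaces,
to find a singular point on the lines through a general point of $Y$.
Theorem~\ref{thm:singular} does this for all admissible bundles.

\subsection{Hypersurfaces with Many Obstructed Planes}
The bounds $2D_k+k-2$ and $2D_k+k$ of \cite{BR} hold for every smooth
hypersurface. Corollary~\ref{cor:planes} lowers them to $D_k$ and
$D_k+k+1$ under its hypothesis. That hypothesis is automatic for
planes on smooth cubics, but it is a real restriction in general.
For example, on a Fermat hypersurface of degree $d\ge4$, the lines
through the vertex in \S\ref{subsec:examples} have a normal summand
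$\calO(2-d)$. They form an obstructed family of dimension $n-3$.

Without the hypothesis, Theorem~\ref{thm:singular} still restricts a
possible counterexample. Suppose that $n\ge D_k$ and that
$R\subset F_k(X)$ is a component of dimension greater than
$\delta_k$. Then every $(k-1)$-plane contained in a member of $R$
lies in a member of $R$ that also contains an obstructed
$(k-1)$-plane. We do not know whether such a component can exist on
a smooth hypersurface.

\begin{thebibliography}{HMP98}

\bibitem[AK77]{AK}
A.~B. Altman and S.~L. Kleiman, \emph{Foundations of the theory of
Fano schemes}, Compos. Math. \textbf{34} (1977), no.~1, 3--47.

\bibitem[Bez95]{Bez}
R.~Bezrukavnikov, \emph{Koszul property and Frobenius splitting of
Schubert varieties}, arXiv:alg-geom/9502021, 1995.

\bibitem[BR21]{BR}
R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces},
Duke Math. J. \textbf{170} (2021), no.~10, 2263--2288.

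\bibitem[Can20]{Canning}
S.~Canning, \emph{On a conjecture on the variety of lines on a Fano
complete intersection}, arXiv:2002.04713, 2020.

\bibitem[Dem88]{Demailly}
J.-P. Demailly, \emph{Vanishing theorems for tensor powers of an ample
vector bundle}, Invent. Math. \textbf{91} (1988), 203--220.

\bibitem[DK19]{DK}
O.~Debarre and A.~Kuznetsov, \emph{Gushel--Mukai varieties: linear
spaces and periods}, Kyoto J. Math. \textbf{59} (2019), 897--953.

\bibitem[DM98]{DM}
O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces
lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann.
\textbf{312} (1998), 549--574.

\bibitem[Fle81]{Flenner}
H.~Flenner, \emph{Divisorenklassengruppen quasihomogener
Singularit\"aten}, J. Reine Angew. Math. \textbf{328} (1981), 128--160.

\bibitem[HMP98]{HMP}
J.~Harris, B.~Mazur, and R.~Pandharipande, \emph{Hypersurfaces of low
degree}, Duke Math. J. \textbf{95} (1998), no.~1, 125--160.

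\bibitem[IM94]{IM}
S.~P. Inamdar and V.~B. Mehta, \emph{Frobenius splitting of Schubert
varieties and linear syzygies}, Amer. J. Math. \textbf{116} (1994),
1569--1586.

\bibitem[Kol96]{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer-Verlag, Berlin, 1996.

\bibitem[KPS18]{KPS}
A.~Kuznetsov, Yu.~Prokhorov, and C.~Shramov, \emph{Hilbert schemes of
lines and conics and automorphism groups of Fano threefolds},
Jpn. J. Math. \textbf{13} (2018), 109--185.

\bibitem[K\"uc95]{Kuchle}
O.~K\"uchle, \emph{On Fano 4-folds of index 1 and homogeneous vector
bundles over Grassmannians}, Math. Z. \textbf{218} (1995), 563--575.

\bibitem[Laz04]{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
Springer-Verlag, Berlin, 2004.

\bibitem[LT10]{LT}
J.~M. Landsberg and O.~Tommasi, \emph{On the Debarre--de Jong and
Beheshti--Starr conjectures on hypersurfaces with too many lines},
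Michigan Math. J. \textbf{59} (2010), no.~3, 573--588.

\bibitem[MR85]{MR}
V.~B. Mehta and A.~Ramanathan, \emph{Frobenius splitting and cohomology
vanishing for Schubert varieties}, Ann. of Math. (2) \textbf{122}
(1985), 27--40.

\bibitem[Muk89]{Mukai}
S.~Mukai, \emph{Biregular classification of Fano 3-folds and Fano
manifolds of coindex 3}, Proc. Natl. Acad. Sci. USA \textbf{86}
(1989), 3000--3002.

\bibitem[Sta06]{Starr}
J.~M. Starr, \emph{Fano varieties and linear sections of
hypersurfaces}, arXiv:math/0607133, 2006.

\bibitem[Yu26]{Yu}
C.~Yu, \emph{Dimensions of Fano schemes of lines on hypersurfaces},
arXiv:2610.38812, 2026.

\end{thebibliography}
\end{document}
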